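\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\def\<{\langle}\def\>{\rangle}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large\bf Semi-pushed fronts of a distribution-function-valued SPDE}
\smallskip
\centerline{\Large\bf and their genealogies}
\bigskip

\begin{quote}
{\bf Abstract.} We study two reaction-diffusion equations with noise of variance $1/N$: the equation for the distribution function of an interacting Fleming-Viot process with selection, and the equation with Wright-Fisher white noise. For all semi-pushed fronts, which carry an index $\alpha\in(1,2)$, we prove that the front position and the frequencies of neutral labels converge jointly on the time scale $N^{\alpha-1}$. This establishes the scaling predicted by Birzu, Hallatschek and Korolev. The predicted genealogy is the Beta$(2-\alpha,\alpha)$ coalescent. We show that this is correct for the Fleming-Viot process, but false for the Wright-Fisher equation with every semi-pushed reaction term. In the latter case we identify the correct $\Lambda$-coalescent, which depends on the whole travelling wave.
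\end{quote}

\section{Introduction}

The frequency of a type invading a population on the line, with about $N$ individuals per unit length, is described by the stochastic partial differential equation (SPDE)
\begin{equation}\label{WF}
\partial_tu=\Delta u+f(u)+\sqrt{u(1-u)/N}\,\dot W .
\end{equation}
A second equation with the same drift describes a population of about $N$ individuals whose traits mutate as Brownian motions and whose fitness depends on their rank. The fraction $u_t(x)$ of individuals with trait above $x$ solves
\begin{equation}\label{FV}
du_t(x)=[\Delta u_t(x)+f(u_t(x))]dt+N^{-1/2}\int_0^1\!\!\int_0^1 1_{\{a\le u_t(x)\le b\}}\sqrt{\gamma(a,b)}\,W(dt,da,db).
\end{equation}
For $f=0$ this is, up to a change of the space variable, the distribution-function-valued SPDE of Wang, Yang and Zhou \cite{WYZ}. They proved its strong well-posedness, building on Xiong \cite{X}; see also Dawson and Li \cite{DL}, and Koskela and Tough \cite{KT} for \eqref{WF}. The present paper is about the behavior of these populations over long times.

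We assume that $f\in C^2[0,1]$, $f(0)=f(1)=0$, $f>0$ on $(0,1)$, $f'(0)=1$ and $f'(1)<0$. Let $c\ge2$ be the minimal speed of a travelling wave, so that $U''+cU'+f(U)=0$ has a decreasing solution from $1$ to $0$. Let $\la\le\mu$ be the roots of $y^2-cy+1=0$, and put
\[
\sigma=\mu-\la,\qquad \alpha=\mu/\la,\qquad T=N^{\alpha-1}.
\]
If $c>2$, then $U$ decays at the fast rate $\mu$ (see \cite{AW,R}), and we translate it so that $U(x)\sim e^{-\mu x}$ at $+\infty$.

Birzu, Hallatschek and Korolev \cite{BHK1,BHK2} divided noisy fronts into three classes. \emph{Pulled} fronts have $\alpha=1$. Their phenomenology is due to Brunet, Derrida, Mueller and Munier \cite{BDMM}, and rigorous results include \cite{MMQ,BBS,M}. \emph{Fully pushed} fronts have $\alpha>2$. They have Gaussian fluctuations and a Kingman genealogy; see \cite{EFHP}, and \cite{EP} for a bistable model. In between are the \emph{semi-pushed} fronts:
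\begin{equation}\label{semi}
1<\alpha<2,\qquad\text{that is,}\qquad 2<c<3/\sqrt2 .
\end{equation}
For these, \cite{BHK1,BHK2} predict fluctuations on the time scale $N^{\alpha-1}$ and a genealogy given by the Beta$(2-\alpha,\alpha)$ coalescent. The closest rigorous results are those of Tourniaire \cite{T} and Foutel-Rodier, Schertzer and Tourniaire \cite{FST}. They concern a branching Brownian motion with a prescribed space-dependent branching rate. Its limit is an $\alpha$-stable branching process, whose genealogy is a time-changed Beta coalescent. That model has no interaction, so it does not describe how a front moves in response to a large family. To our knowledge, no limit theorem was known for \eqref{WF} or \eqref{FV} under \eqref{semi}, which we assume from now on.

As in \cite{HN,DF}, we follow ancestry by giving the individuals neutral labels $1,\dots,n$. Let $\rho^i_t(x)\ge0$ be the continuous density of label $i$ and $\rho=\sum_i\rho^i$. For $\phi_1,\dots,\phi_n\in C_c^2(\R)$ we require that
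\[
W^i_t(\phi_i):=\<\rho^i_t-\rho^i_0,\phi_i\>-\int_0^t\<\rho^i_s,\phi_i''+r(u_s)\phi_i\>ds
\]
are continuous martingales and that their sum has quadratic variation $N^{-1}\int_0^tQ_s(\phi)ds$. There are two models.
\begin{itemize}
\item[(WF)] Here $u=\rho\le1$, $r(u)=f(u)/u$ and
$Q(\phi)=\sum_i\<\rho^i,\phi_i^2\>-\int(\sum_i\rho^i\phi_i)^2dx$. We put $V=U$ and $V_\infty=1$.
\item[(FV)] Here $\int\rho=1$, $u(x)=\int_x^\infty\rho$, $r=f'$ and
\[
Q(\phi)=\frac12\sum_{i,j}\iint(\phi_i(x)-\phi_j(y))^2\gamma(u(x),u(y))\rho^i(x)\rho^j(y)\,dxdy .
\]
The function $\gamma>0$ is symmetric and Lipschitz, normalized by $\int_0^1\gamma(0,b)db=1$. We put $V=-U'$ and $V_\infty=\mu$.
\end{itemize}
Then $u$ solves \eqref{WF} or \eqref{FV}, respectively. Our results hold for every solution of these martingale problems.

Write $\|v\|_0^2=\int v^2e^{cx}dx$ and fix $p_0$ in the simplex $\mathbb S$ of probability vectors in $\R^n$. We start near the wave: the initial data are deterministic, $u_0$ is uniformly continuous, $\rho_0\le CV$, $\rho_0$ vanishes for large $x$, and
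\begin{equation}\label{init}
\|u_0-U\|_\infty+\|u_0-U\|_{L^1}+\|u_0-U\|_0+\sum_i\|\rho^i_0-p^i_0V\|_0\le1/\log N .
\end{equation}
For example, one can cut $U$ off smoothly at $x=N$ and take $\rho_0^i=p^i_0\rho_0$.

\emph{The main result}, Theorem \ref{main}, describes the limit on the time scale $T$. Events of size $z>0$ occur with intensity proportional to $z^{-1-\alpha}dz$, and they are compensated. At each event the front jumps forward by $\la^{-1}\log(1+z)$, and the descendants of one individual replace a fraction
\begin{equation}\label{theta}
1-(1+z)^{-\theta},\qquad \theta=\|U'\|_0^2/\|V\|_0^2,
\end{equation}
of the population at the front.

\emph{The applications}, Theorems \ref{levy}--\ref{notbeta}, identify the L\'evy process followed by the front and the two genealogies. In (FV) we have $\theta=1$, which gives the Beta$(2-\alpha,\alpha)$ coalescent. In (WF) we always have $\theta>c^2/4>1$, so the predicted genealogy is never the right one. We do not treat the limit $t\to\infty$ for fixed $N$.

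The proof rests on the following observation. A large family is born at distance of order $\log N$ ahead of the front, and it reaches the front spread over a time of order $\sqrt{\log N}$. The front therefore keeps its shape even while it makes a jump. Its position and its labels then obey an ordinary differential equation driven by the incoming flux, and the limit is an equation of Marcus type \cite{Ma}. We borrow the relaxation equation for the phase from Stannat \cite{S}, and we identify the flux by the log-Laplace method for superprocesses.

Section 2 proves the stability of the front and Section 3 proves the limit theorem. Section 4 contains the applications.

{\bf Notations:} We write $\<\phi,\psi\>=\int\phi\psi\,dx$ and $\phi_y=\phi(\cdot-y)$. Besides $\|\cdot\|_0$, with inner product $(\cdot,\cdot)_0$, we use
\[
\|v\|_1^2=\|v\|_0^2+\|v'\|_0^2,\qquad \|v\|_*^2=\int v^2\min(e^{cx},e^{\mu x})dx .
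\]
Note that $\sup_xv(x)^2e^{cx}\le C\|v\|_1^2$. In both models $u=I\rho$, where $I$ is the identity or the tail integral; $I^*$ is its adjoint. We fix
\[
\ep=\min(\alpha-1,2-\alpha)/100,\qquad \beta=(\alpha-\ep)\la\in(c/2,\mu),\qquad K=\log\log N .
\]
The constant $C$ does not depend on $N$, and $X\preceq Y$ means $|X|\le CK^CY$. All limits are taken as $N\to\infty$.

\section{Stability of the front}

In Sections 2 and 3 we work in the frame moving at speed $c$. Thus $\Delta$ is replaced by $\cA=\Delta+c\partial_x$, with formal adjoint $\cA^*=\Delta-c\partial_x$, and
\[
d\rho^i=(\cA+r(u))\rho^idt+dW^i,\qquad du=(\cA u+f(u))dt+dW^0,\qquad W^0(\phi)=\sum_iW^i(I^*\phi).
\]
Since $r$ is bounded, $\<\rho_t,e^{bx}\>$ is integrable and locally bounded in $t$ for all $b>0$. Hence the $W^i$ extend in the usual way to martingale measures that integrate the exponentially growing test functions used below. In both models, also for complex $\phi$ and with $|\phi|=\max_i|\phi_i|$,
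\begin{equation}\label{Q}
|Q(\phi)|\le C\<\rho,|\phi|^2\>,\qquad
\Big|Q(\phi)-\sum_i\<\rho^i,\phi_i^2\>\Big|\le C\<u\rho,|\phi|^2\>+C\<\rho,|\phi|\>^2 .
\end{equation}
For (FV) this uses that $u(y)$ is uniformly distributed under $\rho(y)dy$.

We have $(\cA+f'(U))U'=0$ and $(\cA+r(U))V=0$. The corresponding adjoint solutions are
\[
\varphi=-e^{cx}U'/\|U'\|_0^2,\qquad \psi=e^{cx}V/\|V\|_0^2 .
\]
They and their derivatives are $O(e^{cx})$ at $-\infty$. At $+\infty$ the wave equation gives $U=e^{-\mu x}+O(e^{-2\mu x})$, and this expansion can be differentiated twice. Therefore, with $\kappa=V_\infty/\|U'\|_0^2$, the functions
\begin{equation}\label{asym}
\la I^*\varphi-\kappa e^{\la x},\qquad \varphi'-\la\varphi,\qquad \psi-\theta\kappa e^{\la x},\qquad \psi'-\la\theta\kappa e^{\la x}
\end{equation}
are bounded on $[0,\infty)$.

\begin{lemma}\label{gap}
There is $c_0>0$ such that, if $(\Psi,b)$ is any translate of $(U',f'(U))$ or of $(V,r(U))$, then
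\[
(v,(\cA+b)v)_0-(v,\Psi)_0^2/\|\Psi\|_0^2\le-c_0\|v\|_1^2 .
\]
\end{lemma}
\begin{proof}
Conjugation by $e^{cx/2}$ turns $\cA+b$ into $\Delta+b-c^2/4$. The limits of $b$ at $\pm\infty$ are at most $1<c^2/4$, so the essential spectrum is negative. The eigenfunction $\Psi$ has one sign, so $0$ is the top eigenvalue, and it is simple and isolated. This gives the bound with $\|v\|_0$ on the right. Since $b$ is bounded, a convex combination with the trivial bound $-\|v'\|_0^2+C\|v\|_0^2$ gives the claim. A translation multiplies both sides by the same constant.
\end{proof}

\begin{lemma}\label{noise}
Let $dZ^\circ=(\cA-1)Z^\circ dt+dW^0$ with $Z^\circ_0=0$. Then $\PP\{\sup_{t\le N}\|Z^\circ_t\|_\infty>N^{-1/3}\}\to0$.
\end{lemma}
\begin{proof}
We may use the original frame. We have $\E u_t(x)\le\min(1,Ce^{Ct-x})$ and $u(1-u)\le Cf(u)$. Integrating the mild equation over $x$ gives
$\E\int_0^t\int u(1-u)dxds\le C(1+t)$.
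The quadratic variation of $W^0(\phi)$ has rate at most $CN^{-1}\<u(1-u),\tilde\phi\>$, where $\tilde\phi=\phi^2$ in (WF) and $\tilde\phi=\|\phi\|_{L^1}|\phi|$ in (FV).

Take for $\phi$ the difference of the damped heat kernels at space-time points $\xi$ and $\xi+h$, with $|h|\le2$. Then $\iint\tilde\phi\le C|h|^{1/2}$. Apply the Burkholder-Davis-Gundy inequality, bound five of the six factors using $u(1-u)\le1$, and integrate over $\xi$. This gives
\[
\E\int_{[0,N+2]\times\R}|Z^\circ(\xi+h)-Z^\circ(\xi)|^{12}d\xi\le CN^{-5}|h|^3 .
\]
In the same way $\E\int|Z^\circ|^{12}d\xi\le CN^{-5}$. Summing the Sobolev embedding $W^{1/5,12}\subset C^0$ over unit squares yields $\E\sup|Z^\circ|^{12}\le CN^{-5}$. Now use Markov's inequality.
\end{proof}

We next decompose the solution. For $0\le i\le n$ let $dZ^i=(\cA+1)Z^idt+dW^i$ with $Z^i_0=0$. Put
\[
\delta^0=u-U_\Phi,\qquad \delta^i=\rho^i-p^iV_\Phi\ \ (i\ge1),\qquad v^i=\delta^i-Z^i\ \ (i\ge0).
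\]
Here the phase $\Phi$ and the frequencies $p^i$ start from $0$ and $p_0^i$ and solve
\[
\dot\Phi=\<v^0,\varphi_\Phi\>,\qquad \dot p^i=\<v^i,\psi_\Phi\> .
\]
(Freeze them if $|\Phi|$ reaches $N$.) The size of the perturbation is measured by
\[
e_t^2=\sum_{i=0}^n\big(\|v^i_t\|_1^2+\|Z^i_t\|_*^2\big).
\]
Let $g(x)=e^{\la x}\int_0^1\min(1,e^{\sigma(x-y)})dy$. It equals $e^{\la x}$ for $x\ge1$, it is $O(e^{\mu x})$ at $-\infty$, and $(\cA^*+1)g=-\sigma e^{\la x}1_{[0,1]}$. For $i\ge1$ define
\[
z^i=\<Z^i,g\>,\qquad A^i_t=\sigma\int_0^t\!\!\int_0^1e^{\la x}Z^i_s(x)dxds,\qquad M^i_t=W^i_t(e^{\la x}).
\]
One can think of $z^i$ as the mass of label $i$ on its way to the front, and of $A^i$ as the mass that has arrived. Finally put $a=e^{\la\Phi}$ and
\begin{gather*}
Y=a(1+\la\<\delta^0,\varphi_\Phi\>),\qquad \bar a=Y-\kappa\sum_iz^i,\\
P^i=\<\rho^i,\psi_\Phi\>-\theta\kappa z^i/a,\qquad q^i=P^i-p^i\Big(\sum_jP^j-1\Big).
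\end{gather*}
We will see that $(\bar a,q)$ is close to $(a,p)$ and satisfies a simple equation.

Fix $t_*>0$ and a small constant $\ep_0>0$. Let $\zeta$ be the minimum of $t_*T$ and the first time at which one of the following fails:
\begin{itemize}
\item[(a)] $\|\delta^0_t\|_\infty\le\ep_0$, $|p_t|\le2$ and $|\bar a_t-a_t|+|q_t-p_t|\le(\log N)^{-1/10}$;
\item[(b)] $Y_t\le K$ and $\int_0^t\sum_{i\ge0}\|Z_s^i\|_*^2ds\le(\log N)^{-1/4}$;
\item[(c)] $a_t\ge1/K$.
\end{itemize}
A \emph{remainder} is a process $R=R'+R''$ on $[0,\zeta]$, started at $0$, where $\dot R'\preceq e^2+1/N$ and $R''$ is a continuous martingale with $d\<R''\>/dt\preceq1/N$. The letter $R$ denotes various remainders. We also put
\[
H_t=\<\rho_t,e^{\beta x}\>,\qquad \Sigma=\frac1N\int_0^\zeta\<\rho_t,e^{2\la x}\>dt .
\]

\begin{proposition}\label{stab}
(i) For all $i$, $\sup_{t\le\zeta}\|v^i_t\|_0^2+\int_0^\zeta e_t^2dt\preceq(\log N)^{-1/4}$. In particular $\E\sup|R|^2\preceq(\log N)^{-1/2}$ for every remainder.

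(ii) On $[0,\zeta]$, with $A=\sum_iA^i$,
\begin{equation}\label{ode}
dz^i=dM^i-dA^i+dR,\qquad d\bar a=\kappa\,dA+dR,\qquad dq^i=\frac{\theta\kappa}{\bar a}(dA^i-q^idA)+dR .
\end{equation}

(iii) $\E\{H_t;t\le\zeta\}\preceq1$ uniformly in $t$, and $\E\Sigma\preceq1$.

(iv) With probability tending to one, either $\zeta=t_*T$ or $a_\zeta=1/K$. For $\chi\in C_c^2(\R)$ and $i\ge1$, the suprema over $[0,\zeta]$ of $\|\delta^0\|_\infty$, $|\<\delta^i,\chi_\Phi\>|$ and $\mathrm{dist}(p,\mathbb S)$ tend to zero in probability.
\end{proposition}

\begin{proof}
All statements refer to $t\le\zeta$. Since $\delta^0\ge-\min(\ep_0,U_\Phi)$, we have $Y\ge a/2$ if $\ep_0$ is small. Consequently
\begin{equation}\label{mass}
|\Phi|\le\la^{-1}\log(2K),\qquad \<u+\rho,e^{\la x}\>\le CY\le CK .
\end{equation}
Call $\phi$ \emph{local} if $\phi\preceq\min(1,e^{\mu x})$. For such $\phi$, the Cauchy-Schwarz inequality gives $\<|Z^i|+|v^i|,|\phi|\>\preceq e$. Also $\int W^i(dt,\phi)$ is a remainder for $i\ge1$, by \eqref{Q} and \eqref{mass}. The proof has four steps.

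{\bf Step 1.} Put $\bar f=\int_0^1f'(U_\Phi+s\delta^0)ds$. Then
\begin{align*}
\partial_tv^0&=(\cA+\bar f)v^0+\dot\Phi U'_\Phi+(\bar f-1)Z^0,\\
\partial_tv^i&=(\cA+r(u))v^i-\dot p^iV_\Phi+(r(u)-1)Z^i+p^i\big[(r(u)-r(U_\Phi))V_\Phi+\dot\Phi V'_\Phi\big].
\end{align*}
The usual energy identity applies. Indeed $u-Z^0$ and $\rho^i-Z^i$ solve heat equations whose sources are locally bounded in time in $L^1(e^{cx/2}dx)$, hence in the norm dual to $\|\cdot\|_1$.

Take the inner product of each equation with $v^i$. By (a), the potentials are within $C\ep_0$ of $f'(U_\Phi)$ and $r(U_\Phi)$. By Lemma \ref{gap} and the definition of $\dot\Phi$ and $\dot p^i$, the first two terms on the right contribute at most $-\frac12c_0\|v^i\|_1^2$. Next, $|\bar f-1|+|r(u)-1|\le C(u+U_\Phi)$. Splitting the integral at $0$ and using $c=\la+\mu$ and \eqref{mass},
\[
\int(u+U_\Phi)|Z^iv^i|e^{cx}dx\le C\|Z^i\|_*\|v^i\|_1\Big[1+\int_0^\infty(u+U_\Phi)^2e^{\la x}dx\Big]^{1/2}\preceq\|Z^i\|_*\|v^i\|_1 .
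\]
The last bracket in the second equation has $\|\cdot\|_0$-norm $\preceq\|v^0\|_0+\|Z^0\|_*$. Integrating in time, first for $i=0$ and then for $i\ge1$, we obtain (i) from \eqref{init} and (b). Here we also use $T/N=N^{\alpha-2}$.

{\bf Step 2.} The first equation in \eqref{ode} follows from the equation for $g$, because $M^i-W^i(g)$ is a remainder. Since $(\cA^*+f'(U))\varphi=0$ and $\<U',\varphi\>=-1$,
\[
dY=\la a\Big[\dot\Phi\<\delta^0,\la\varphi_\Phi-\varphi'_\Phi\>+\<f(u)-f(U_\Phi)-f'(U_\Phi)\delta^0,\varphi_\Phi\>\Big]dt+\la aW^0(dt,\varphi_\Phi).
\]
By \eqref{asym}, $\la\varphi_\Phi-\varphi'_\Phi$ and $\la aI^*\varphi_\Phi-\kappa g$ are local. Moreover $\dot\Phi\preceq e$ and $\varphi_\Phi\preceq\min(e^{cx},e^{\mu x})$. Hence
\begin{equation}\label{Y}
dY=\kappa\sum_idM^i+dR,\qquad \bar a-a\preceq e .
\end{equation}
This gives the second equation in \eqref{ode}.

Similarly $\psi_\Phi-\theta\kappa g/a$ and $\psi'_\Phi-\la\theta\kappa g/a$ are local, so $P^i-p^i\preceq e$. We have
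\[
d\<\rho^i,\psi_\Phi\>=\big[\<(r(u)-r(U_\Phi))\rho^i,\psi_\Phi\>-\dot\Phi\<\rho^i,\psi'_\Phi\>\big]dt+W^i(dt,\psi_\Phi).
\]
Insert $\rho^i=p^iV_\Phi+v^i+Z^i$ and subtract $\theta\kappa\,d(z^i/a)$. The result is
\[
dP^i=p^i\Xi\,dt+\frac{\theta\kappa}adA^i+dR,\qquad
\Xi=\<(r(u)-r(U_\Phi))V_\Phi,\psi_\Phi\>-\dot\Phi\<V,\psi'\>\preceq e .
\]
The point is that $\Xi$ does not depend on $i$.

Test $\rho^i\ge0$ and the identity $I\rho=u$ against translates by $\Phi$ of a fixed smooth bump function. This shows that $\mathrm{dist}(p,\mathbb S)\preceq e$. Thus $\sum_jP^j-1\preceq e$ and $q-p\preceq e$. Since $\dot p\preceq e$, we get
\[
dq^i=\frac{\theta\kappa}{a}(dA^i-p^idA)+dR .
\]
As $\dot A^i\preceq e$ and $\bar a\ge a/2$, replacing $(a,p)$ by $(\bar a,q)$ only changes the remainder. This proves (ii).

{\bf Step 3.} The drift of $H$ is
\[
-(\beta-\la)(\mu-\beta)H+\<(r(u)-1)\rho,e^{\beta x}\>.
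\]
For $x\ge\Phi+C$ we have $u\le2\ep_0$, and the region $x\le\Phi+C$ is controlled by \eqref{mass}. For small $\ep_0$ the drift is therefore at most $-c_1H+CK^C$ with $c_1>0$. Since $H_0\le C$, we get $\E\{H_t;t\le\zeta\}\preceq1$.

By \eqref{Y} and $0<Y\le K$, the martingale $M=\sum_iM^i$ satisfies $\E\<M\>_\zeta\preceq1$. The same splitting of space and \eqref{Q} give $\<M\>_\zeta\ge\Sigma/2-CK^CT/N$. This proves (iii).

Define $\ell$ by $e^{\la\ell}=N^{3/4}$, and let $\Sigma^\ell$ be the part of $\Sigma$ coming from $x\le\ell+1$. Then
\begin{equation}\label{near}
\E\Sigma^\ell\preceq TN^{-1}e^{(2\la-\beta)\ell}\le N^{-24\ep}.
\end{equation}
For $i\ge1$ the function $h^i=e^{\la x}Z^i$ solves $dh^i=(\Delta+\sigma\partial_x)h^idt+e^{\la x}dW^i$. Its kernel is $G_t(y-x-\sigma t)$, where $G_t$ is the heat kernel, and
\begin{equation}\label{kern}
\int_0^\infty G_t(d-\sigma t)^2dt\le C|d|^{-1/2},\qquad d\in\R .
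\end{equation}
Now $\|Z^i\|_*^2=\int(h^i)^2m\,dx$, where $m(x)=\min(e^{\sigma x},e^{(\mu-2\la)x})$. This weight decays exponentially at both ends because $1<\alpha<2$. The convolution of $m$ with $|d|^{-1/2}$ is at most $C(1+|y|)^{-1/2}$. The It\^o isometry, applied to the noise stopped at $\zeta$, therefore gives
\begin{equation}\label{small}
\E\int_0^\zeta\|Z^i_t\|_*^2dt\le C\E\Sigma^\ell+C\ell^{-1/2}\E\Sigma\preceq(\log N)^{-1/2}.
\end{equation}
The same bound holds for $Z^0=I\sum_iZ^i$. Indeed in (FV) we have $e^{\la x}Z^0(x)=\sum_i\int_0^\infty e^{-\la s}h^i(x+s)ds$, while $m(x-s)\le m(x)e^{(2\la-\mu)s}$ and $2\la-\mu<\la$.

{\bf Step 4.} By \eqref{Y} and optional stopping, $\PP\{Y_\zeta=K\}\le C/K$. Together with \eqref{small} this shows that (b) causes the stopping with vanishing probability.

Suppose that a process $D$ satisfies $D\preceq e$, $D_0\preceq1/\log N$ and $dD=O(K^Ce)dt+dR$. Averaging over time intervals of length at most one and using (i), we find
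\[
\sup_{t\le\zeta}|D_t|\preceq(\log N)^{-1/8}+\sup|R| .
\]
This applies to $\bar a-a$, to $q-p$ and to $\<\delta^i,\chi_\Phi\>$. The same argument applies to $\mathrm{dist}(p,\mathbb S)$.

It remains to bound $\|\delta^0\|_\infty$. On the event $\sup|Z^\circ|\le N^{-1/3}$ of Lemma \ref{noise}, the function $\hat u=u-Z^\circ$ solves
\[
\partial_t\hat u=\cA\hat u+f(u)+Z^\circ .
\]
The source is bounded. By \eqref{init}, $u$ is therefore within $o(1)$ of a function whose modulus of continuity in $(t,x)$ does not depend on $N$. Let $\ell_0=2\la^{-1}\log K$.

On $[-\ell_0,\ell_0]$ we have $\int_0^\zeta\int(\delta^0)^2dxdt\to0$ by (i), and $|\dot\Phi|\le1$. Hence $\delta^0\to0$ uniformly there. On $[\ell_0,\infty)$ we have $\int u\le CKe^{-\la\ell_0}\to0$, so $u\to0$ uniformly there. On $(-\infty,-\ell_0]$ we have $u\ge1-2\ep_0$, so $f(u)\ge c_2(1-u)$ with $c_2>0$. The initial and boundary values of $1-\hat u$ on this half-line are $o(1)$, and the maximum principle gives $1-\hat u\le o(1)$. Thus $\sup_{t\le\zeta}\|\delta^0_t\|_\infty\to0$.

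In particular (a) causes the stopping with vanishing probability, and (iv) follows.
\end{proof}

The next lemma says that the flux is nearly nonnegative and that $z^i$ is small most of the time.

\begin{lemma}\label{flux}
For $i\ge1$,
\[
\E\int_0^\zeta(\dot A^i_t)_-^2dt\preceq N^{-24\ep},\qquad \E\int_0^\zeta(z^i_t)^2dt\preceq\log^2N .
\]
\end{lemma}
\begin{proof}
Write $h^i=h'+h''$, where $h'$ is driven by the noise in $(-\infty,\ell+1]$ and $h''$ by the rest. By \eqref{kern} and \eqref{near}, the expected integral of $(h')^2$ over $[0,\zeta]$ times any unit interval is $\preceq N^{-24\ep}$.

Let $x\in[0,1]$ and $y\in[\ell,\ell+1]$. Let $\nu_{x,y}$ be the law of the time at which the diffusion with generator $\Delta+\sigma\partial_x$, started at $x$, hits $y$. The strong Markov property, applied to the kernel, gives
$h''_t(x)=\int_0^th''_{t-s}(y)\nu_{x,y}(ds)$.
By Jensen's inequality,
\[
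\int_0^\zeta(h''_t(x))_-^2dt\le\int_0^\zeta\int_\ell^{\ell+1}(h''_t(y))_-^2dydt .
\]
Since $\rho^i\ge0$, we have $h^i(y)\ge-CK^Ce^{-\sigma y}-e^{\la y}|v^i(y)|$. So the expectation of the right side is
$\preceq Te^{-2\sigma\ell}+e^{-\sigma\ell}+N^{-24\ep}$.
As $e^{\sigma\ell}=T^{3/4}$, the first bound follows.

Let $S_t$ be the semigroup of $\cA^*+1$ and let $s_0=\log^2N$. For $b\in[\la,\mu]$ we have $S_sg\le Ce^{bx-(b-\la)(\mu-b)s}$. For $t\ge s_0$,
\[
z^i_t=\<Z^i_{t-s_0},S_{s_0}g\>+\int_{t-s_0}^tW^i(ds,S_{t-s}g),
\]
and for $t<s_0$ only the stochastic integral, taken from $0$, is present. Taking $b=\la$, the square of the stochastic integral contributes at most $Cs_0\E\Sigma$. For the first term take $b=\beta$ on $x\ge0$ or $b=c-\beta$, whichever gives the smaller bound, and use $|Z^i|\le\rho+2V_\Phi+|v^i|$. It is then $\preceq N^{-10}(1+H_{t-s_0})$. The same bound on $|Z^i|$ gives $z^i\preceq1$. Hence $(z^i_t)^2$ is $\preceq$ the squared stochastic integral plus $N^{-10}(1+H_{t-s_0})$, and Proposition \ref{stab}(iii) finishes the proof.
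\end{proof}

\section{Convergence of the front and the labels}

Consider binary branching Brownian motion $\{\xi_j(t)\}$ with branching rate $1$ and generator $\Delta$. Since $0<\la<1$, the additive martingale $\sum_je^{\la(\xi_j(t)-ct)}$ has a limit $\mathcal W$ of mean one; see \cite{K}. For $\mathrm{Re}\,s\ge0$ put $\omega(s)=1-\E e^{-s\mathcal W}$. By the branching property, $y(x)=\omega(se^{\la x})$ solves $(\cA^*+1)y=y^2$. Define
\[
B=\frac1\sigma\int_\R e^{-\mu x}\omega(e^{\la x})^2dx,\qquad
\Gamma_*=\frac{2^{1-\alpha}\sigma BV_\infty\kappa^\alpha}{\Gamma(-\alpha)}\in(0,\infty).
\]

For $X=(x,q)\in\R\times\R^n$ and $z>-1$, let
\[
J_i(X,z)=\big(x+\log(1+z),\ \mathbf e_i+(1+z)^{-\theta}(q-\mathbf e_i)\big),\qquad D_i=\partial_x+\theta(\mathbf e_i-q)\cdot\nabla_q,
\]
where $\mathbf e_i$ is the $i$th unit vector. Define
\[
\cL G(X)=\Gamma_*\sum_iq^i\int_0^\infty\big[G(J_i(X,z))-G(X)-zD_iG(X)\big]z^{-1-\alpha}dz .
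\]
On $\R\times\mathbb S$ this generates a Markov process. Its second coordinate solves the Poisson-driven equation of a $\Lambda$-Fleming-Viot process \cite{BL,DL}. Its first coordinate is a L\'evy process built from the same Poisson measure.

\begin{theorem}\label{main}
Assume \eqref{semi} and \eqref{init}. In both models the following hold.

(i) For all $t_*>0$ and $\chi\in C_c^2(\R)$, in the moving frame,
\[
\sup_{t\le t_*T}\Big[\|u_t-U_{\Phi_t}\|_\infty+\sum_i|\<\rho^i_t-p^i_tV_{\Phi_t},\chi_{\Phi_t}\>|\Big]\to0\quad\text{in probability.}
\]

(ii) The finite-dimensional distributions of $(\la\Phi_{tT},p_{tT})_{t\ge0}$ converge to those of the Markov process with generator $\cL$ started at $(0,p_0)$.
\end{theorem}

\subsection{Increments of the driving martingales}

\begin{lemma}\label{omega}
For $\mathrm{Re}\,s\ge0$ we have $\mathrm{Re}\,\omega(s)\ge0$, $|\omega(s)|\le\min(2,|s|)$, and
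\[
|\omega(s)-s|\le C\min(|s|,|s|^\alpha),\qquad |\omega(s)-s+Bs^\alpha|\le C|s|^2 .
\]
\end{lemma}
\begin{proof}
The first two assertions are clear. The function $se^{\la x}-\omega(se^{\la x})$ is $o(e^{\la x})$ at $-\infty$ and $O(e^{\la x})$ at $+\infty$. Variation of constants therefore gives
\[
s-\omega(s)=\frac1\sigma\int_\R e^{-\mu x}\omega(se^{\la x})^2dx+\frac1\sigma\int_{-\infty}^0(e^{-\la x}-e^{-\mu x})\omega(se^{\la x})^2dx .
\]
The last term is $O(|s|^2)$ since $\mu<2\la$. The first term equals $Bs^\alpha$ for $s>0$ by translation, and hence for $\mathrm{Re}\,s\ge0$ by analyticity and continuity.
\end{proof}

We now cut time into blocks of length about $\tau=N^{2\ep}$. Let $t_0=0$. By Lemma \ref{flux} we can choose deterministic times $t_k\in[k\tau,(k+\frac12)\tau]$ such that
\begin{equation}\label{quiet}
\sum_k\E\{|z_{t_k}|^2;t_k\le\zeta\}\le N^{-\ep}.
\end{equation}
Let $\tau_k=t_{k+1}-t_k$, and let $m_*$ be the last index with $t_{m_*}<t_*T$. Let $k_*$ be the first $k$ such that $k=m_*$, or $t_k\ge\zeta$, or $a_{t_k}\le K^{-1/2}$. For $k<k_*$ put $I_k=[t_k,t_{k+1}\wedge\zeta]$ and
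\[
\Delta^i_k=\kappa(M^i_{t_{k+1}\wedge\zeta}-M^i_{t_k})/\bar a_{t_k}.
\]
Sums over $k$ below run over $k<k_*$, and $\E_k$ denotes conditional expectation at time $t_k$.

Call $I_k$ \emph{interrupted} if $\zeta\le t_{k+1}$. There is at most one such block, and
\begin{equation}\label{int}
\PP\{\text{some block is interrupted}\}\to0 .
\end{equation}
Indeed, by \eqref{ode} and Lemma \ref{flux}, with probability tending to one $\bar a$ decreases by at most $(\log N)^{-1/10}$ within any block. Then $a$ cannot fall from $K^{-1/2}$ to $K^{-1}$ in one block, and Proposition \ref{stab}(iv) applies.

\begin{proposition}\label{stable}
Let $F_k(z)=\int_{\R^n}(e^{\mathrm i\xi\cdot z}-1)\hat F_k(d\xi)$, where $\hat F_k$ is a complex measure known at time $t_k$. Suppose that all $|\hat F_k|$ are dominated by one fixed measure with finite moments of all orders. Then
\[
\E\sum_k\Big|\E_kF_k(\Delta_k)-\frac{\tau_k}T\,\Gamma_*\sum_iq^i_{t_k}\int_0^\infty[F_k(z\mathbf e_i)-z\partial_iF_k(0)]z^{-1-\alpha}dz\Big|\to0 .
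\]
\end{proposition}

\begin{proof}
Recall that $\int_0^\infty(e^{\mathrm i\xi z}-1-\mathrm i\xi z)z^{-1-\alpha}dz=\Gamma(-\alpha)(-\mathrm i\xi)^\alpha$. It suffices to treat $F(z)=e^{\mathrm i\xi\cdot z}-1$ with an error $(1+|\xi|)^Co(1)$. In this proof $\preceq$ may also hide a power of $1+|\xi|$.

{\bf Step 1.} On $I_k$ put
\[
s_i=-\mathrm i\xi_i\kappa/\bar a_{t_k},\qquad w_i=2\omega(s_ie^{\la x}/2N),\qquad d_i=Nw_i-s_ie^{\la x}.
\]
Then $(\cA^*+1)d_i=Nw_i^2/2$ and $\mathrm{Re}\,d_i\ge0$. By Lemma \ref{omega} and interpolation,
\begin{equation}\label{d}
d_i\preceq\min(e^{\la x},T^{-1}e^{\mu x})\le N^\ep T^{-1}e^{\beta x},\qquad
d_i+2^{1-\alpha}Bs_i^\alpha T^{-1}e^{\mu x}\preceq e^{2\la x}/N .
\end{equation}
Consider
\[
\mathcal E_t=\exp\Big\{-\sum_i\big[s_i(M^i_t-M^i_{t_k})+\<\rho^i_t,d_i\>\big]\Big\},
\]
which satisfies $|\mathcal E_t|\le1$. The martingale part of the exponent is $-\sum_iW^i(Nw_i)$. By It\^o's formula, the drift of $\mathcal E$ is $\mathcal E_t\Theta_t$, where
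\[
\Theta=-\sum_i\<(r(u)-1)\rho^i,d_i\>+\frac N2\Big[Q(w)-\sum_i\<\rho^i,w_i^2\>\Big].
\]

{\bf Step 2.} The second term of $\Theta$ is $\preceq1/N+e^2$. To see this, use \eqref{Q}, \eqref{mass} and $w_i\preceq\min(1,e^{\la x}/N)$, together with the bound
\[
u\rho\le u^2+\rho^2\preceq e^{-2\mu x}+\sum_{j\ge0}(\delta^j)^2\qquad(x\ge0).
\]
In the first term of $\Theta$ we replace $(r(u)-1)\rho^i$ by $p^i(r(U_\Phi)-1)V_\Phi$. The difference is
\[
\preceq\min(1,e^{-\mu x})(|\delta^0|+|\delta^i|)+|\delta^0\delta^i|1_{\{x\ge0\}} .
\]
By \eqref{d} the cost is $\preceq e/T+e^2$. Replacing $d_i$ by $-2^{1-\alpha}Bs_i^\alpha T^{-1}e^{\mu x}$ then costs $\preceq1/N$. Finally,
\[
\<(r(U)-1)V,e^{\mu x}\>=-\big[e^{\mu x}(V'+\la V)\big]_{-\infty}^\infty=\sigma V_\infty ,
\]
and translation by $\Phi$ multiplies this by $a^\alpha$. Hence
\[
\Theta_t=\frac{\Gamma_*\Gamma(-\alpha)}T\Big(\frac{a_t}{\bar a_{t_k}}\Big)^\alpha\sum_ip^i_t(-\mathrm i\xi_i)^\alpha+\Theta'_t,\qquad \Theta'\preceq e^2+\frac eT+\frac1N .
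\]
By Proposition \ref{stab}(i), the integral of $|\Theta'|$ over all blocks tends to zero.

{\bf Step 3.} We have
\[
T^{-1}\sum_k\int_{I_k}(|a_t-a_{t_k}|+|p_t-p_{t_k}|)dt\preceq\tau T^{-1/2}.
\]
By \eqref{d} and Proposition \ref{stab}(iii),
\[
T^{-1}\E\sum_k\int_{I_k}|\mathcal E_t-1|dt\preceq(\tau/T)^{1/2}+N^\ep/T .
\]
Using also (a), we may therefore replace $\int_{I_k}\mathcal E_t\Theta_tdt$ by $\tau_kT^{-1}\Gamma_*\Gamma(-\alpha)\sum_iq^i_{t_k}(-\mathrm i\xi_i)^\alpha$, with total error tending to zero in $L^1$.

At the two ends of an uninterrupted block, $\mathcal E$ differs from $1$ and from $e^{\mathrm i\xi\cdot\Delta_k}$ by $\preceq N^\ep T^{-1}(H_{t_k}+H_{t_{k+1}})$. The expected sum of these differences is $\preceq N^\ep/\tau\to0$. An interrupted block contributes at most a constant, and \eqref{int} applies.
\end{proof}

Taking $F=1-\exp(-z_i^2/b^2)$ gives, for every $b>0$,
\begin{equation}\label{tail}
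\limsup_N\E\sum_k\min(1,|\Delta_k|^2/b^2)\le Cb^{-\alpha}.
\end{equation}
Now take $F=(1-e^{-z_i^2})(1-e^{-z_j^2})$ with $i\ne j$. This function vanishes on the axes. So the expected number of blocks in which both $|\Delta_k^i|$ and $|\Delta_k^j|$ exceed $b$ tends to zero. By \eqref{tail} and the Cauchy-Schwarz inequality, the other blocks contribute at most $Cb^{1-\alpha/2}$ to the sum below. Letting $b\to0$ gives
\begin{equation}\label{cross}
\E\sum_k\min(1,|\Delta^i_k|)\min(1,|\Delta^j_k|)\to0,\qquad i\ne j .
\end{equation}

\subsection{The limiting martingale problem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X=(\log\bar a,q)$ and $X_k=X_{t_k\wedge\zeta}$. Let $G$ be smooth and bounded, with bounded derivatives of all orders.

{\bf Step 1.} On $I_k$ put $y^i_t=\kappa(A^i_t-A^i_{t_k})/\bar a_{t_k}$. By \eqref{ode} and It\^o's formula,
\begin{equation}\label{dG}
dG(X_t)=\frac{\bar a_{t_k}}{\bar a_t}\sum_iD_iG(X_t)\,dy^i_t+dR ,
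\end{equation}
and the same equation holds for the coordinates of $X$. If there were no remainder and only $y^i$ were present, the solution would be $X_t=J_i(X_k,y^i_t)$.

Let $\eta_k$ be $CK^C$ times the sum of the following quantities: $|z_{t_k}|$, $|z_{t_{k+1}}|$, the integrals $\int_{I_k}(\dot A^i)_-dt$, and the oscillations on $I_k$ of the finitely many remainders used in this proof. For an interrupted block the term $z_{t_{k+1}}$ is omitted, here and below. By \eqref{quiet}, Lemma \ref{flux} and Doob's inequality,
\begin{equation}\label{eta}
\E\sum_k\eta_k^2\to0 .
\end{equation}
On an uninterrupted block the first equation in \eqref{ode} gives
\[
y^i_t\ge-\eta_k,\qquad |y^i_{t_{k+1}}-\Delta^i_k|\le\eta_k,\qquad \int_{I_k}|dy^i|\le|\Delta^i_k|+3\eta_k .
\]

Fix a large $L$. Consider an uninterrupted block with $|\Delta_k|\le L/2$ and $\eta_k\le1/(100n)$. On it $\bar a_t/\bar a_{t_k}$ stays in $[1/2,nL+2]$, so the coefficients of \eqref{dG} are Lipschitz with constants depending only on $L$. By Gronwall's lemma, for each $i$,
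\[
X_t=J_i(X_k,y^i_t)+O_L\Big(\sum_{j\ne i}|\Delta^j_k|+\eta_k\Big).
\]
Insert this in the $i$th term of \eqref{dG} and integrate. We obtain
\begin{equation}\label{block}
G(X_{k+1})-G(X_k)=\sum_i\big[G(J_i(X_k,y^i_{t_{k+1}}))-G(X_k)\big]+R_{t_{k+1}}-R_{t_k}+O_L(\epsilon'_k),
\end{equation}
where
\[
\epsilon'_k=\sum_{i\ne j}|\Delta^i_k\Delta^j_k|+\eta_k(|\Delta_k|+\eta_k).
\]

{\bf Step 2.} Let $\chi_L$ be smooth, with values in $[0,1]$, equal to $1$ on $[-1/4,L]$ and supported in $[-1/2,2L]$. Put
\[
F_k(z)=\sum_i\chi_L(z_i)[G(J_i(X_k,z_i))-G(X_k)],\qquad
G_k=G(X_k)+\frac\kappa{\bar a_{t_k}}\sum_iz^i_{t_k}D_iG(X_k).
\]
The difference $y^i_{t_{k+1}}-\Delta^i_k$ equals $-\kappa(z^i_{t_{k+1}}-z^i_{t_k})/\bar a_{t_k}$ plus the increment of a remainder. Expand \eqref{block} to first order in this difference. The linear terms in $z$ cancel against the correction in $G_k$, and we get
\[
G_{k+1}-G_k=F_k(\Delta_k)+R_{t_{k+1}}-R_{t_k}+O_L(\epsilon'_k).
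\]
By \eqref{tail}, \eqref{cross} and \eqref{eta}, the expected sum of these errors tends to zero.

On every other block the error is at most $C(1+\eta_k)$, with $C$ independent of $L$. By \eqref{int}, \eqref{tail} and \eqref{eta}, these blocks contribute at most $CL^{-\alpha}+o(1)$ in expectation.

Now apply Proposition \ref{stable} to $F_k$. The cutoff $\chi_L$ changes $\cL G$ by at most $CL^{-\alpha}$, and $G_k-G(X_k)\to0$ in $L^1$ by \eqref{quiet}. Letting $N\to\infty$ and then $L\to\infty$, we conclude that
\begin{equation}\label{mp}
\E\Big\{\Upsilon\Big[G(X_{m\wedge k_*})-G(X_{l\wedge k_*})-\sum_{l\le k<m\wedge k_*}\frac{\tau_k}T\cL G(X_k)\Big]\Big\}\to0 .
\end{equation}
The convergence is uniform over $l\le m$ and over random variables $|\Upsilon|\le1$ known at time $t_l$.

{\bf Step 3.} Take $G(x,q)=\chi(x/b)$, where $\chi\ge0$ is smooth and bounded, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Then $|\cL G|\le C/b$ for $b\ge1$. So \eqref{mp} gives
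\[
\PP\{a_{t_{k_*}\wedge\zeta}\le K^{-1/2}\}\le C/b+o(1).
\]
Together with \eqref{int}, this shows that $\PP\{k_*=m_*,\ \zeta>t_{m_*}\}\to1$. As $t_*$ is arbitrary, part (i) follows from Proposition \ref{stab}(iv), and the stopping may be removed from \eqref{mp}.

Fix $\xi\in\R$ and $d\ge0$. On $\R\times\mathbb S$, the functions $e^{\mathrm i\xi x}\pi(q)$, with $\pi$ a polynomial of degree at most $d$, form a finite-dimensional space. It is invariant under $\cL$, as one sees by expanding a monomial and using $\sum_iq^i=1$. Let $\mathbf G$ be a basis, cut off away from $\R\times\mathbb S$, and write $\cL\mathbf G=\mathbf B\mathbf G$ on $\R\times\mathbb S$. Since $\mathrm{dist}(q,\mathbb S)\to0$, \eqref{mp} and the discrete Gronwall lemma give
\[
\E\{\Upsilon\,\mathbf G(X_m)\}=e^{(t_m-t_l)\mathbf B/T}\,\E\{\Upsilon\,\mathbf G(X_l)\}+o(1).
\]
The limit process satisfies this identity exactly. By induction on the number of times, we get convergence of the finite-dimensional distributions along times $t_k$ with $t_k/T\to t$.

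Finally, Proposition \ref{stable} shows that $\Delta_k\to0$ in probability for any deterministic choice of $k$. By Step 1, the oscillation of $X$ on that block then tends to zero in probability. Since $X-(\la\Phi,p)\to0$ uniformly by (a) and (c), part (ii) follows.
\end{proof}

\section{Applications}

\subsection{Motion of the front}

We return to the original frame and put $m_t=\sup\{x:u_t(x)\ge1/2\}$.

\begin{theorem}\label{levy}
For \eqref{WF} and \eqref{FV}, the process $m_{tT}-m_0-ctT$ converges in finite-dimensional distributions to the L\'evy process $\Phi^\infty$ with
\[
\log\E e^{\mathrm i\xi\Phi^\infty_1}=\Gamma_*\int_0^\infty\big[(1+z)^{\mathrm i\xi/\la}-1-\mathrm i\xi z/\la\big]z^{-1-\alpha}dz .
\]
This process has finite variance and negative mean $\E\Phi^\infty_1=\pi\Gamma_*/(\la\alpha\sin\pi\alpha)$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{main} with $n=1$, and use that $U$ is strictly decreasing. The mean comes from the identity $\int_0^\infty[\log(1+z)-z]z^{-1-\alpha}dz=\pi/(\alpha\sin\pi\alpha)$.
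\end{proof}

Thus, on this time scale, both the loss of speed and the diffusion constant are of order $N^{1-\alpha}$, as predicted in \cite{BHK1}.

\subsection{Genealogies}

Let $\nu_\theta$ be the image of $\Gamma_*z^{-1-\alpha}dz$ under the map \eqref{theta}, so that
\begin{equation}\label{nu}
\nu_\theta([y,1))=\frac{\Gamma_*}\alpha\big[(1-y)^{-1/\theta}-1\big]^{-\alpha},\qquad0<y<1 .
\end{equation}
Put $\Lambda_\theta(dy)=y^2\nu_\theta(dy)$. Since $\sum_iq^i(\mathbf e_i-q)=0$ on $\mathbb S$, the operator $\cL$ acts on functions of $q$ as the generator of the $\Lambda_\theta$-Fleming-Viot process.

Sample finitely many individuals independently at time $tT$, from the density proportional to $\rho_{tT}\,\chi(\cdot-m_{tT})$, where $0\le\chi\in C_c^2(\R)$ and $\chi\not\equiv0$. By Theorem \ref{main} and the duality in \cite{BL}, their labels converge in law to those obtained as follows. Run the $\Lambda_\theta$-coalescent \cite{P} for time $t$, and label its blocks independently according to $p_0$. These laws, for all $t$ and $p_0$, determine $\Lambda_\theta$. In this sense we call the $\Lambda_\theta$-coalescent the \emph{limiting genealogy}.

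Model (FV) is the interacting Fleming-Viot process of \cite{WYZ}, in which an individual with a fraction $b$ of the population ahead of it has fitness $f'(b)$. Note that
\[
\int_0^u\!\!\int_u^1[f'(a)-f'(b)]\,dbda=f(u).
\]
So \eqref{FV} is the equation of \cite{WYZ} with the noise shifted by the bounded deterministic function $\sqrt N[f'(a)-f'(b)]/\sqrt{\gamma(a,b)}$. By the Cameron-Martin theorem, it inherits the strong well-posedness proved there.

\begin{theorem}\label{beta}
In model (FV), for all admissible $f$ and $\gamma$, the limiting genealogy is the Beta$(2-\alpha,\alpha)$ coalescent:
\[
\Lambda_\theta(dy)=\Gamma_*y^{1-\alpha}(1-y)^{\alpha-1}dy .
\]
\end{theorem}
\begin{proof}
Here $V=-U'$, so $\theta=1$. Differentiate \eqref{nu}.
\end{proof}

\begin{theorem}\label{notbeta}
In model (WF), the limiting genealogy is the $\Lambda_\theta$-coalescent with
\[
\theta=\frac{\int U'(x)^2e^{cx}dx}{\int U(x)^2e^{cx}dx}>\frac{c^2}4>1 .
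\]
It is not a Beta$(2-\alpha',\alpha')$ coalescent for any $\alpha'$, even up to a constant change of time.
\end{theorem}
\begin{proof}
Integration by parts gives
\[
\|U'\|_0^2=\frac{c^2}4\|U\|_0^2+\int\big((e^{cx/2}U)'\big)^2dx ,
\]
and the last integral is positive. By \eqref{nu}, the tail of $\nu_\theta$ is of order $y^{-\alpha}$ as $y\to0$ and of order $(1-y)^{\alpha/\theta}$ as $y\to1$. For the Beta$(2-\alpha',\alpha')$ coalescent these orders are $y^{-\alpha'}$ and $(1-y)^{\alpha'}$. Equality would force $\theta=1$.
\end{proof}

\noindent{\bf Remark.} The standard example is $f(u)=u(1-u)(1+bu)$ with $2<b<4$. Here $U(x)=(1+e^{\mu x})^{-1}$ with $\mu^2=\alpha=b/2$, and $U'=-\mu U(1-U)$. Under the probability measure proportional to $U^2e^{cx}dx$, the variable $1-U$ has the Beta$(1+1/\alpha,1-1/\alpha)$ law. Hence in model (WF)
\[
\theta=\frac{(\alpha+1)(2\alpha+1)}{6\alpha},
\]
which increases from $1$ to $5/4$ across the semi-pushed range.

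The difference between the two models comes from the weights $\varphi$ and $\psi$. The first measures how a perturbation moves the front, and the second measures how it changes the labels. They coincide in (FV) and differ in (WF). The Beta prediction thus has the right exponent for small mergers, but in (WF) it underestimates the large ones.

\end{document}
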